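# Chaos on Most of the Energy Shell in the Classical Analogue of the Hofstadter Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a charge in the potential $V_0(\cos x+\cos y)$ and a uniform perpendicular magnetic field. For every sufficiently weak field and an explicit range of high energies, we prove that a single chaotic ergodic component fills all but a small fraction of the energy shell. Its Poincaré map is Bernoulli, its Lyapunov exponent is obtained asymptotically, and almost all of its trajectories are unbounded and have no drift. In particular, the flow has positive Kolmogorov–Sinai entropy with respect to Liouville measure.

## 1. Introduction

Hofstadter's study of Bloch electrons in a magnetic field [1] has a simple classical counterpart: a charge in an egg-crate potential with a uniform field. Espinosa, Martín-Delgado, Niella, Páramo and Rodríguez-Laguna [2] examined it numerically. They found area-filling Poincaré maps, positive Lyapunov exponents and trajectories resembling random walks. Related simulations appear in [3]. At large cyclotron radius the guiding centre moves mainly near the turning points of the orbit [4]. Fogler, Dobin, Perel and Shklovskii [5], following Baskin et al. and Laikhtman, argued that most of phase space is chaotic once this displacement exceeds the length scale of the potential.

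These observations concern sets of positive measure, which horseshoes do not provide. Until recently, such results required singular or specially designed potentials [6, 7], tailored perturbations [8], or noise [9]. In 2026 a preprint by OpenAI [10] proved that the standard map has positive metric entropy at large parameter $k$. Slijepčević [11] then showed that this entropy is $\log k+O(1)$ and that the exponent is large outside an area $O(1/\log k)$. Both theorems concern that exact family of maps. We know of no positive-measure result for the flow of [2], at any value of its parameters.

In this work we prove one. The flow reduces to a perturbation of the fourfold web map [12], whose topological diffusion was studied in [13]. For a $C^5$ neighbourhood of that map we obtain a Bernoulli component of nearly full area. We also obtain the exponent, including its additive constant, with an error decaying as a power of the kick strength.

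Our strategy comes from [10]. We take from it the shortfall from maximal growth as the quantity to control, and two kinds of estimate: a product bound across stretches of fast growth, and the scarcity of cancellations. For the latter we also borrow its matching of past and future scales, its cubic relation and its nested coverings. We prove everything in the form needed here, and add two ideas.

- For the web map, the past and future terms of the cubic relation can cancel identically. We exclude this by comparing four consecutive times.
- We replace the multiscale balances of [10, 11] by a short descent through scales and a square-function estimate.

The paper is arranged as follows. Sect. 2 derives the kick map. Sect. 3 states the results and relates them to the indicators used in [2]. Sect. 4 introduces an auxiliary indicator, the deficit. Sect. 5 treats cancellations, and Sect. 6 bounds the deficit and completes the proofs. Sect. 7 contains our conclusions.

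## 2. Equations of Motion and the Kick Map

The equations and the energy are
$$\ddot x=B\dot y+V_0\sin x,\qquad \ddot y=-B\dot x+V_0\sin y,\qquad E=\tfrac12(\dot x^2+\dot y^2)+V_0(\cos x+\cos y).\tag{2.1}$$
Energy shells are taken modulo the lattice $2\pi\mathbb Z^2$. A reflection and a shift by $(\pi,\pi)$ allow us to assume $B,V_0>0$. Put
$$\mu=\frac{V_0}{B^2},\qquad R=\frac{\sqrt{2E}}{B},\qquad \kappa=\mu\sqrt{\frac{2\pi}{R}} .$$
Here $R$ is the cyclotron radius and $\kappa$ is the kick strength. We fix $s_0\in(0,1)$ and work in the regime
$$\kappa\ge\kappa_0(s_0),\qquad R\ge\kappa^{40},\qquad |\cos 2R|\ge s_0. \tag{2.2}$$
Throughout, $\kappa_0$ is sufficiently large. Constants in $O(\cdot)$ and $\lesssim$ depend at most on $s_0$.

Measure time in units of $1/B$. Introduce the guiding centre $(X,Y)=(x+\dot y,\,y-\dot x)$ and write $(\dot x,\dot y)=-r(\sin\varphi,\cos\varphi)$. Then
$$x=X+r\cos\varphi,\qquad y=Y-r\sin\varphi,\qquad r^2=R^2-2\mu(\cos x+\cos y),\tag{2.3}$$
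$$\dot X=\mu\sin y,\qquad \dot Y=-\mu\sin x,\qquad \dot\varphi=1+\frac\mu r(\sin\varphi\sin y-\cos\varphi\sin x).$$

The ratio $\mu/R$ is small. For real $\varphi$ and $(X,Y)$ in any fixed complex strip, the contraction principle gives a holomorphic solution $r=R+O(\mu/R)$ of (2.3). Hence $\dot\varphi=1+O(\mu/R)$. The shell is a three-torus with Liouville measure proportional to $dX\,dY\,d\varphi/\dot\varphi$, and the maps between sections $\varphi=\text{const}$ preserve $dX\,dY$.

The rotation $(X,Y,\varphi)\mapsto(-Y,X,\varphi-\pi/2)$ is a symmetry. Let $f$ be the map from $\varphi=-\pi/4$ to $\varphi=\pi/4$, followed by this rotation. Then $f^4$ is the Poincaré map of the section $\varphi=-\pi/4$. We use the coordinates $(p,q)=(X+R-\pi/4,\;Y+R-\pi/4)$, and set $\iota(p,q)=(q,p)$ and $\bar f=\iota f^{-1}\iota$.

**Proposition 1.** *In the regime (2.2), with $\omega=2R-\pi/2$ and*
$$f_0(p,q)=(\kappa\sin p+\omega-q,\;p),$$
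*we have*
$$\|f-f_0\|_{C^5}\le\kappa^{-3},\qquad \|\bar f-f_0\|_{C^5}\le\kappa^{-3},\qquad |\sin\omega|\ge s_0.\tag{2.4}$$

*Proof.* Use $\varphi\in[-\pi/4,\pi/4]$ as the independent variable, with $dt=d\varphi/\dot\varphi$. Take complex initial data with $|\mathrm{Im}\,X_0|,|\mathrm{Im}\,Y_0|\le1/\kappa$. While $(X,Y)$ stays in a fixed strip, we have $\ddot x,\ddot y=O(R)$, $|\dot y|\ge R/2$ and $|\dot x|\gtrsim R|\varphi|$. Integration by parts gives
$$X-X_0=-\Big[\frac{\mu\cos y}{\dot y}\Big]-\int\frac{\mu\,\ddot y\cos y}{\dot y^2}\,dt=O(\mu/R).$$
Thus $x=X_0+R\cos\varphi+O(\mu/R)$.

Compare $Y-Y_0=-\mu\int\sin x\,dt$ with $-\mu\int\sin(X_0+R\cos\varphi)\,d\varphi$. On $|\varphi|\le\mu^{-1/2}$ the two differ by $O(\mu^{3/2}/R)$. On the remaining range, integration by parts bounds each of them by $O(\mu^{3/2}/R)$.

By van der Corput's lemma, $\mu\int e^{\pm iR\cos\varphi}d\varphi=O(\kappa)$ on every subinterval. Therefore $\mathrm{Im}\,Y$ is bounded by an absolute constant, and the solution never leaves a sufficiently wide fixed strip. Stationary phase now gives the quarter-turn map
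$$(X_0,Y_0)\mapsto\big(X_0,\;Y_0-\kappa\sin(X_0+R-\pi/4)\big)+O(\mu^{3/2}/R).$$
The error is $O(\kappa^{3/2}R^{-1/4})=O(\kappa^{-8.5})$. By Cauchy's estimates it is $O(\kappa^{-3.5})$ in $C^5$ on the reals. Integrating backwards treats the inverse in the same way. Composition with the rotation gives (2.4), since $|\sin\omega|=|\cos2R|$. ∎

## 3. Standard Chaos Indicators: Rigorous Results

**Theorem 1.** *There is an absolute constant $\gamma>0$ with the following property. In the regime (2.2), the energy shell contains an invariant set of relative Liouville measure $1-O(\kappa^{-\gamma})$ on which:*

*(a) the flow is ergodic and the Poincaré map is Bernoulli;*

*(b) almost every trajectory has largest Lyapunov exponent*
$$\frac{2B}{\pi}\Big(\log\frac\kappa2+O(\kappa^{-\gamma})\Big);\tag{3.1}$$

*(c) almost every trajectory $\mathbf r(t)=(x(t),y(t))$ is unbounded in the plane, and $\mathbf r(t)/t\to0$.*

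*The Kolmogorov–Sinai entropy of the flow on the whole shell is also given by (3.1).*

This will follow from a statement about maps of $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$.

**Theorem 2.** *Let $f$ be any area-preserving $C^5$ diffeomorphism of $\mathbb T^2$ whose lift satisfies (2.4), with $\kappa\ge\kappa_0(s_0)$. Then $f$ is Bernoulli on an invariant set $\Lambda$ of relative area $1-O(\kappa^{-\gamma})$. Its exponent on $\Lambda$ and its metric entropy on $\mathbb T^2$ both equal $\log(\kappa/2)+O(\kappa^{-\gamma})$. Almost every orbit in $\Lambda$ has an unbounded lift of sublinear growth.*

### 3.1 Poincaré Map

By (a), a typical orbit equidistributes over a set of nearly full area. Consequently, every lattice-periodic real-analytic first integral is constant on the shell.

### 3.2 Lyapunov Exponent

The first two conditions in (2.2) hold whenever
$$2\pi\mu^{40/21}\le R\le2\pi\mu^2/\kappa_0^2 .$$
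Hence, for every $V_0\neq0$ and every sufficiently small $B\ne0$, the exponent is positive on a set of positive volume in the full phase space. As $B\to0$, this set occupies a fraction at least $1-O(\kappa_0^{-\gamma})-Cs_0-o(1)$ of the volume below the upper energy, with $C$ absolute. Up to a constant factor, that energy is the crossover predicted in [5].

### 3.3 Correlation Function and Power Spectrum

The Bernoulli property settles these two indicators for observables sampled on the section. On $\Lambda$, every square-integrable observable of zero mean has a correlation function tending to zero and an absolutely continuous power spectrum.

## 4. An Auxiliary Indicator: The Deficit

### 4.1 Definitions

From now on $f$ is as in Theorem 2. The symbols $\mathbb P$ and $\mathbb E$ refer to normalized area. Put
$$M=\kappa+2,\qquad c=0.99,\qquad\theta=10^{-10}.$$
Along an orbit $z_l=(p_l,q_l)$,
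$$A_l=Df(z_l)=\begin{pmatrix}v_l&-1\\1&0\end{pmatrix}+O(M^{-3}),\qquad v_l=\kappa\cos p_l .$$
We have $\|A_l^{\pm1}\|\le M$, and the derivatives of $f$ up to order five are $O(M)$.

Call a vector *horizontal* or *vertical* if its angle with that axis is $O(M^{-c})$. If $|A_lw|\ge M^c|w|$, then $A_lw$ is horizontal. If $|A_lu|\le M^{-c}|u|$, then $u$ is vertical. Statements about the past follow by using $\bar f$.

Let $T_{i,j}$ be the derivative from time $i$ to time $j$. For $i<j$ define
$$g(i,j)=\log_M\|T_{i,j}\|,\qquad \Delta(i,j)=j-i-g(i,j),\qquad d_l=\max\{g(l,l+1),\,1-\theta\},$$
$$D(i,j)=\sum_{l=i}^{j-1}d_l-g(i,j),\qquad h(i,j)=\frac{D(i,j)}{j-i},\qquad e_n=\mathbb E\,h(0,n).$$
The quantity $\Delta$ is the shortfall of [10], up to normalization. The *deficit* $D$ discounts small one-step losses. Both are superadditive, so $e_{2n}\ge e_n$. Also,
$$0\le D\le\Delta\le D+\theta(j-i),\qquad \mathbb P\{g(l,l+1)<1-\theta\}\lesssim M^{-\theta}.\tag{4.1}$$
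Lengthening an interval by one step increases $D$ or $\Delta$ by at most $2$. Our main estimate is the following.

**Proposition 2.** *$e_N\lesssim M^{-\theta}\log M$ for every power of two $N$.*

We shall often use a counting principle, which is a form of Pliss's lemma [14]. Suppose each point $x$ of a set $Z\subset(a,b]$ is the right end of an interval $(y,x]\subset(a,b]$ on which a nonnegative sequence has average at least $\beta$. Then $|Z|$ is at most $\beta^{-1}$ times the sum of the sequence over $(a,b]$. Indeed, choosing these intervals greedily from the right gives a disjoint cover of $Z$.

### 4.2 Hyperbolic Times

Let $w_l=T_{a,l}w_a$ with $|w_a|=1$. We call $j>a$ a *hyperbolic time* for $w_a$ if
$$|w_l|\le M^{-c(j-l)}|w_j|\qquad(a\le l<j).$$
Apply the counting principle to $d_l-\log_M(|w_{l+1}|/|w_l|)$. The number of non-hyperbolic times in $(a,b]$ is then at most
$$200\,\big(D(a,b)+g(a,b)-\log_M|w_b|\big).\tag{4.2}$$

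Consider a line $z_0(\tau)$ with unit direction $w_0$. Let $\nu_0=w_0^\perp$, oriented so that $w_0\wedge\nu_0=1$. Denote the images of these vectors by $w_l,\nu_l$, and the first component of $w_l$ by $t_l$. Let $\rho_j^*$ be the number for which $\nu_j+\rho_j^*w_j$ has first component zero.

**Lemma 1.** *Suppose $j$ is a hyperbolic time for $w_0$ at $\tau_*$. Put $L=|t_j(\tau_*)|$, $\xi=t_j(\tau_*)(\tau-\tau_*)$ and $\partial=d/d\xi$. For $|\xi|\le20$, $0\le l\le j$ and $2\le k\le5$,*
$$|\partial z_l|\lesssim M^{-c(j-l)},\qquad|\partial^kz_l|\lesssim M^{1-kc-kc(j-l)},\qquad|\partial^4\rho_j^*|\lesssim M^{-1.92}L^{-2}.\tag{4.3}$$
*In particular, $w_j$ is horizontal and $\partial p_j=t_j/t_j(\tau_*)=1+O(M^{-0.98}|\xi|)$.*

*Proof.* At $\xi=0$ we have $M^{-(j-l)}\le|\partial z_l|\le2M^{-c(j-l)}$. Assume inductively that, for $i<l$ and $|\xi|\le20$,
$$|\partial z_i|\le3M^{-c(j-i)},\qquad |\partial^kz_i|\le M^{-kc(j-i)}.$$
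By the chain rule, $\partial^kz_{i+1}=A_i\partial^kz_i+O(M^{1-kc(j-i)})$. Since $\partial^kz_0=0$,
$$|\partial^kz_l|\lesssim\sum_{i<l}M^{l-i}M^{-kc(j-i)}\lesssim M^{1-kc-kc(j-l)}.$$
For large $M$ this closes the induction. The case $k=2$ also gives $|w_l|\gtrsim LM^{-(j-l)}$ on the whole window.

Put $\rho_l=-\langle\nu_l,w_l\rangle/|w_l|^2$. Then $\rho_0=0$ and $\nu_l+\rho_lw_l=w_l^\perp/|w_l|^2$. Hence
$$\rho_{l+1}-\rho_l=-\frac{\langle A_lw_l^\perp,w_{l+1}\rangle}{|w_l|^2|w_{l+1}|^2},\qquad \rho_j^*-\rho_j=\frac{(w_j)_2}{|w_j|^2\,t_j}.$$
Let $n=j-l$. The first expression is $O(M^{2n}L^{-2})$. For $1\le k\le4$, the bounds already proved give
$$\frac{|\partial^kw_l|}{|w_l|}+\frac{|\partial^kw_{l+1}|}{|w_{l+1}|}+\frac{|\partial^kA_l|}{M}\lesssim M^{-0.98kn}.$$
Its fourth derivative is therefore $O(M^{-1.92n}L^{-2})$, which we sum over $n\ge1$. The fourth derivative of the second expression is $O(M^{-3.92}L^{-2})$. ∎

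### 4.3 Product Estimates

Fix times $a<i<b$ and unit vectors $e,e'$. Let $\Gamma$ be the set of points $z_i$ for which $i$ is a hyperbolic time both for $e$, iterated forward from $a$, and for $e'$, iterated backward from $b$.

For $z_i\in\Gamma$, Lemma 1 maps a segment through $z_a$ with direction $e$ onto an *unstable leaf*. This is a graph over $|p-p_i|\le19$ with slope $O(M^{-c})$. Orbits on it are $O(M^{-c(i-l)})$ apart at times $l\in[a,i]$. The *stable leaf* is defined in the same way from $b$, and is a graph over $q$.

**Lemma 2.** *Let $Q\subset\mathbb R^2$ be a coordinate square of side between $1$ and $4\pi$. Let $Q^+$ be its $O(M^{-c})$-neighbourhood. Suppose $F,G,F^+,G^+$ are nonnegative Borel functions such that, for each $z\in\Gamma$, we have $F^+\ge F(z)$ on the unstable leaf of $z$ and $G^+\ge G(z)$ on its stable leaf. Then*
$$\int_{\Gamma\cap Q}FG\le\frac{1+O(M^{-0.9})}{|Q|}\int_{Q^+}F^+\int_{Q^+}G^+.$$

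*Proof.* Unstable leaves lie in level sets of $\Phi(z)=e\wedge f^{a-i}(z)$. By area preservation, $|\partial_q\Phi|$ is the modulus of the first component of $T_{a,i}e$. By Lemma 1, this is nonzero and constant along a leaf up to a factor $1+O(M^{-0.98})$. Thus two unstable leaves that meet coincide over their common range.

Label an unstable leaf by the height $\sigma_u$ at which it crosses the line containing the left side of $Q$. The label extends smoothly near each point of the leaf, with
$$\partial_q\sigma_u=1+O(M^{-0.98}),\qquad\partial_p\sigma_u=O(M^{-c}).$$
Label stable leaves by $\sigma_s$ in the same way. A stable and an unstable leaf cross at most once. Hence $z\mapsto(\sigma_s,\sigma_u)$ is injective on $\Gamma\cap Q$, with Jacobian $1+O(M^{-0.9})$.

Bound $F(z)$ and $G(z)$ by the averages of $F^+$ and $G^+$ along the two leaves across $Q$, and change variables. The integral is then bounded by a product of two integrals over labels. Each is at most $(1+O(M^{-0.9}))|Q|^{-1/2}$ times the integral of $F^+$ or $G^+$ over $Q^+$, because distinct leaves of one family are disjoint. ∎

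**Lemma 3.** *Let $b-a\ge100m$, with $m\ge1$. Let $F\ge0$ be a Borel function of the values of $h$ on subintervals of $[a-2m,a+2m]$. Let $G\ge0$ be such a function for $[b-2m,b+2m]$. Suppose $F^+$ and $G^+$ dominate $F$ and $G$ when each argument is changed by at most $M^{-m}$. Then*
$$\mathbb E\big[FG\,\mathbf 1_{\{h(a,b)\le8\theta\}}\big]\lesssim\mathbb EF^+\;\mathbb EG^+.$$

*Proof.* Put $n=b-a$. Some coordinate vectors $e,e'$ are expanded by at least $\|T_{a,b}\|/\sqrt2$ under $T_{a,b}$ and $T_{b,a}$ respectively. If $h(a,b)\le8\theta$, then (4.2) shows that $z_i\in\Gamma$ for at least $n/4$ times $i$ in the middle third of $[a,b]$. It suffices to prove the bound with $\mathbf 1_{\{z_i\in\Gamma\}}$ in place of the indicator, for each such $i$ and each of the four choices of $e,e'$.

Orbits on an unstable leaf are $O(M^{-30m})$ apart during $[a-2m,a+2m]$. Their derivative products over that range differ by $O(mM^{-26m})$ and have norms at least one. Hence the arguments of $F$ differ by less than $M^{-m}$. The same holds for $G$ on stable leaves. Now apply Lemma 2 to a fundamental square. ∎

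## 5. Scarcity of Cancellations

Put $\delta=10^{-5}$. A *cancellation of size $n$ at time $i$* is a unit vector $\zeta$ such that
$$|T_{i,i+n}\zeta|\le M^{-(1-\delta)n},\qquad|T_{i,i-n}\zeta|\le M^{-(1-\delta)n}.$$

**Proposition 3.** *A cancellation of size $n$ at a given time has probability $O(e^{-n})$.*

### 5.1 Two Local Tests

Take a line as in Sect. 4.2. For real $\rho$, put $u_l=\nu_l+\rho w_l$, so that $w_l\wedge u_l=1$. Call $j$ *good* for $(\tau,\rho)$ if it is a hyperbolic time and
$$|w_{j+1}|\ge M^c|w_j|,\qquad|u_{j+2}|\le M^{-c}|u_{j+1}|.$$

We describe the past by $\bar f$ on the line $\iota z_0(\tau)$, and mark its quantities with primes. Since $\nu_0'=-\iota\nu_0$, the vector $-\iota u_0$ corresponds to $\rho'=-\rho$.

A pair $(j,j')$ is *good at $\tau$* if, for some $\rho$, the index $j$ is good for $(\tau,\rho)$, the index $j'$ is good in the past for $(\tau,-\rho)$, and
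$$M^{-0.6}\le|t'_{j'}/t_j|\le M^{0.6}.$$
Given $\varepsilon>0$, the pair is *resonant with sign $\pm$* if
$$\pm t'_{j'}/t_j\in[e^{-\varepsilon},e^\varepsilon],\qquad \operatorname{dist}(p'_{j'}\mp p_j-\pi,\,2\pi\mathbb Z)\le\varepsilon,\qquad|\cos p_j|,\,|\cos p'_{j'}|>\varepsilon.$$
We use two tests at $(j,j')$.

- **Test I.** The pair is good and is not resonant.
- **Test II.** The pair is good, and $(j-1,j'-1)$, $(j,j')$, $(j+1,j'+1)$ are resonant with signs $-,+,-$.

The *scale* of a test is $L=\max(|t_j|,|t'_{j'}|)$.

**Lemma 4.** *For every $\eta>0$ there is $\varepsilon>0$ such that the following holds for large $M$. Suppose $\tau_*$ passes a test, with scale $L$. Let $S$ be the set of $\xi\in[-3,3]$ for which $\tau_*+\xi/L$ passes the same test at the same indices. Then the $M^{-3}$-neighbourhood of $S$ has length at most $\eta$.*

*Proof.* The tests are symmetric between past and future. We may therefore assume $L=|t_j(\tau_*)|$ and use the variable $\xi$ of Lemma 1. Put
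$$\lambda=\frac{t'_{j'}(\tau_*)}{t_j(\tau_*)},\qquad\alpha=p_j(\tau_*),\qquad\alpha'=p'_{j'}(\tau_*).$$
Then $M^{-0.6}\le|\lambda|\le1$, and Lemma 1 applies to the past in the variable $\lambda\xi$. For each test we consider a putative sequence of counterexamples with $M\to\infty$. We pass to subsequences freely, taking phases modulo $2\pi$.

*Test II.* We show that the conclusion holds for all small $\varepsilon$ and large $M$, so let also $\varepsilon\to0$. Add the relation
$$p_{j+1}+p_{j-1}=\kappa\sin p_j+\omega+O(M^{-3})$$
to its primed version. The two resonances of sign $-$ then imply, on $S$,
$$\operatorname{dist}(\Theta+2\omega,\,2\pi\mathbb Z)\le2\varepsilon+O(M^{-3}),\qquad\Theta=\kappa(\sin p_j+\sin p'_{j'}).\tag{5.1}$$

Write $p'_{j'}=p_j+\pi+\sigma$, choosing lifts with $|\sigma(0)|\le\varepsilon$. Then
$$\Theta=-2\kappa\sin(\sigma/2)\cos(p_j+\sigma/2).$$
Let $\Sigma$ be the quadratic Taylor polynomial of $\sigma$ at $0$. By (4.3), in $C^1[-4,4]$ we have $\sigma\to0$ and $\kappa(\sigma-\Sigma)=O(M^{-0.97})$.

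Put $H=\kappa\max_{[-4,4]}|\Sigma|$, so that $H\lesssim M$. Since $0\in S$ and $|\sin\omega|\ge s_0$, relation (5.1) gives $H\ge|\Theta(0)|\ge s_0$. Consequently $\Theta/H$ converges in $C^1$ to $P(\xi)\cos(\alpha+\xi)$, where $P$ is a nonzero polynomial.

Remove intervals of total length $\eta/2$ around the finitely many critical points of this limit. On each remaining interval, $\Theta$ is monotone and $|\partial\Theta|$ is comparable to $H$. On the $M^{-3}$-neighbourhood of $S$, the distance in (5.1) is $O(\varepsilon+M^{-2})$. The part of that neighbourhood in the remaining intervals therefore has length at most a constant times $(\varepsilon+M^{-2})(H+1)/H$. This tends to zero, a contradiction.

*Test I.* Fix $\varepsilon\le\eta/20$ small enough for Test II. Consider a point at which $j$ is good. There $w_{j+1}$ is horizontal, $u_{j+1}$ is vertical and $|v_j|\gtrsim M^c$. Since $w_{j+1}\wedge u_{j+1}=1$,
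$$\rho-\rho^*_{j+1}=\frac{(u_{j+1})_1}{t_{j+1}}=O(M^{-3c}L^{-2}).$$
Next, $\nu_j+\rho_j^*w_j=(0,1/t_j)$ and $t_{j+1}=t_j(v_j+O(M^{-c}))$. Applying $A_j$ gives
$$\rho_{j+1}^*-\rho_j^*=\frac{1+O(M^{-3})}{t_jt_{j+1}}=\frac1{t_j^2v_j}+O(M^{-3c}L^{-2}).$$
Now use (4.3) and $|\cos p_j|\gtrsim M^{-0.01}$. We obtain
$$\kappa L^2\rho=P_1(\xi)+\frac1{\cos(\alpha+\xi)}+O\big(M^{-0.9}|\xi|+M^{-1.9}\big),$$
where $P_1$ is a cubic polynomial independent of the point. Add $\lambda^{-2}$ times the corresponding formula for the past. Since $\rho'=-\rho$, on $S$ we get
$$P(\xi)+\frac1{\cos(\alpha+\xi)}+\frac{\lambda^{-2}}{\cos(\alpha'+\lambda\xi)}=O(M^{-0.3}),\tag{5.2}$$
with $P$ cubic. We claim that the limit points of the sets $S$ lie in a compact set of length at most $10\varepsilon$. This gives the desired contradiction.

Suppose first that $\lambda\to0$. Near the zero of the cosine closest to $\alpha'$, split the secant into its simple pole and a holomorphic part. The last term of (5.2) then equals a multiple of $1/(\xi-\xi_0)$, plus a quadratic polynomial, plus $O(\lambda)$. Multiply (5.2) by $\ell(\xi)\cos(\alpha+\xi)$, where $\ell=(\xi-\xi_0)/(1+|\xi_0|)$. This gives
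$$\tilde P\cos(\alpha+\xi)+\ell=o(1),\qquad\deg\tilde P\le4.$$
Divide by $\max(1,\|\tilde P\|)$ and pass to the limit. The result is an entire function that is not identically zero, so there are finitely many limit points.

Suppose instead that $\lambda$ has a nonzero limit. Multiply (5.2) by both cosines and normalize in the same way. The limit equation is
$$P_\infty\cos(\alpha+\xi)\cos(\alpha'+\lambda\xi)+k\big[\cos(\alpha'+\lambda\xi)+\lambda^{-2}\cos(\alpha+\xi)\big]=0,$$
with $(P_\infty,k)\neq(0,0)$. If it does not hold identically, there are again finitely many limit points.

If it holds identically, growth along the imaginary axis forces $P_\infty=0$. It follows that $\lambda=\pm1$ and $\alpha'\equiv\lambda\alpha+\pi$. The first two resonance conditions then hold on the whole window for large $M$. Points of $S$ must violate the third, so their limits satisfy $|\cos(\alpha+\xi)|\le\varepsilon$. This proves the claim. ∎

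### 5.2 Proof of Proposition 3

We may take the time to be $0$ and $n$ to be large. For one of the two coordinate vectors $w_0$ we have $|w_0\wedge\zeta|\ge1/\sqrt2$. By Fubini's theorem it suffices to work on one line with that direction, with $\tau\in[0,2\pi]$. Write $\zeta/(w_0\wedge\zeta)=\nu_0+\rho w_0$.

Since $w_n\wedge u_n=1$, we have $|w_n|\ge M^{(1-\delta)n}/\sqrt2$. The sequences $\log_M|w_l|$ and $-\log_M|u_l|$ have increments at most one, and each gains at least $(1-\delta)n-1$ on $[0,n]$. By the counting principle, each of the three conditions for goodness fails at most $100(\delta n+1)$ times. So at most $0.012n+O(1)$ indices fail to begin a run of four good indices. The same holds in the past.

For each $j\le n/2$ that begins such a run, choose $j'$ with $\big|\log_M(|w'_{j'}|/|w_j|)\big|\le\frac12$. This is possible because $\log_M|w'_l|$ climbs past $n/2$ in steps of at most one. The values $\log_M|w_j|$ at good indices are $c$-separated, so each $j'$ is chosen at most twice. Hence there are at least $n/3$ values of $j$ for which $j'$ also begins a run. Along the two runs the logarithmic ratio changes by at most $0.03$. All four pairs $(j+k,j'+k)$, $0\le k\le3$, are therefore good.

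If one of the four pairs is not resonant, it passes Test I. Otherwise $\cos p_{j+k}$ and $\cos p'_{j'+k}$ have opposite signs for each $k$. At a good index, $t_{l+1}$ has the sign of $v_lt_l$. The signs of the four resonances thus alternate, and one of the two middle pairs passes Test II.

Keep every tenth value of $j$. Our point then passes $k_*=\lceil n/40\rceil$ tests, with both indices increasing and with scales satisfying $L_{k+1}\ge M^4L_k$. There are at most $8^n$ possible lists of indices and types of test.

Fix one list. Let $\mathcal F$ be the set of points that pass its tests and satisfy these scale inequalities. Let $W_k$ be the union of the intervals with centre $\tau\in\mathcal F$ and radius $1/L_k(\tau)$. By Vitali's lemma there is a disjoint subfamily such that every interval meets a selected one of at least half its radius.

If the selected interval has radius $r_*$, the centres assigned to it lie within $3r_*$ of its centre. Their next radii are at most $M^{-3}r_*$. Lemma 4 therefore gives
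$$|W_{k+1}|\le\eta\sum r_*\le\eta|W_k|.$$
Thus $\mathcal F$ has outer measure $O(\eta^{k_*-1})$. Taking $\eta=e^{-160}$ and summing over the lists proves the proposition. ∎

## 6. Analysis Across Scales

In this section the scales $m$ and $N$ are powers of two. Put $K=10^{13}$ and $\beta=1/200$.

A *node* of scale $m$ is a point $a\in m\mathbb Z$. It is *slow* if $h(a-m,a+m)>\theta$. A *bridge* of scale $m$ is a pair of slow nodes $a<b$ of that scale such that
$$100m\le b-a\le Km,\qquad h(a,b)\le5\theta,\qquad h(a,a+2m)\le5\theta.$$

We first show that bridges have probability quadratic in the mean deficit. We then show that a large deficit requires a bridge, a cancellation, or slow nodes of scale one.

### 6.1 Bridges Are Rare

**Lemma 5.** *There is $c_0>0$ with the following property. If $e_N\le c_0$, then*
$$\sum_{2m\le N}\ \max_{a,b}\ \mathbb P\{(a,b)\text{ is a bridge of scale }m\}\lesssim e_N^2.$$

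*Proof.* Put
$$U_m=\mathbb E\big[(h(0,2m)-h(0,m))^2+(h(0,2m)-h(m,2m))^2\big].$$
Let $\bar h$ be the mean of $h(0,m)$ and $h(m,2m)$, so that $0\le\bar h\le h(0,2m)\le1$. By stationarity,
$$\begin{aligned}\tfrac12U_m&=\mathbb E(h(0,2m)-\bar h)^2+\mathbb Eh(0,m)^2-\mathbb E\bar h^2\\&\le3(e_{2m}-e_m)+\mathbb Eh(0,m)^2-\mathbb Eh(0,2m)^2.\end{aligned}$$
Summing gives
$$\sum_{2m\le N}U_m\le6e_N.\tag{6.1}$$

Fix a Lipschitz function $0\le\psi\le1$ that equals one on $[\theta/2,7\theta]$ and is supported in $[\theta/4,8\theta]$. Put $Y_m=\mathbb E\,\psi(h(0,m))^2$. For $n=128m$, let
$$J=|h(0,n)-h(0,m)|+|h(0,n)-h(n-m,n)|.$$
Then
$$\psi(h(0,n))^2\le2\psi(h(0,m))^2\,\mathbf 1_{\{h(0,n)\le8\theta\}}\,\mathbf 1_{\{h(n-m,n)\ge\theta/8\}}+O(J^2).$$
Indeed, if the left side is nonzero and the last indicator vanishes, then $J\ge\theta/8$. In the other cases the Lipschitz bound suffices. Lemma 3 and Markov's inequality give
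$$Y_{128m}\lesssim e_m(Y_m+M^{-m})+U_m+U_{2m}+\dots+U_{64m}.$$
Also $Y_m\lesssim e_m$ for $m<128$. Sum over scales and use (6.1). If $c_0$ is small, the terms $e_mY_m$ can be absorbed, and we obtain
$$\sum_{m\le N}Y_m\lesssim e_N.\tag{6.2}$$

Finally, apply Lemma 3 to a bridge. After enlargement, the event at $b$ has probability $O(e_{2m})$. The enlarged event at $a$ implies $h(a-m,a+m)\ge\theta/2$ and $h(a,a+2m)\le6\theta$. So either $\psi(h(a-m,a+m))=1$, or these two values of $h$ differ by at least $\theta$. Comparing both with $h(a,a+m)$ shows that the event at $a$ has probability $O(Y_{2m}+U_m)$. The lemma now follows from (6.1) and (6.2). ∎

### 6.2 Structure of Slow Intervals

**Lemma 6.** *Let $a,b$ be nodes of scale $m$ with $b-a\ge2m$ and no slow node strictly between them. Then $\Delta(a,b)\le5\theta(b-a)$.*

*Proof.* For matrices $T,T'$ of determinant one and a unit vector $\zeta$,
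$$\|T'T\|\le|T'\zeta|\,\|T\|+\|T'\|\,|T^{-1}\zeta|.$$
To see this, insert the projections onto $\zeta$ and $\zeta^\perp$ between the factors.

Take $T,T'$ to be the blocks of length $m$ on the two sides of a node that is not slow. By (4.1),
$$|T'\zeta|+|T^{-1}\zeta|\ge M^{(1-4\theta)m}.$$
A vector that grew on the first block therefore grows by at least $M^{(1-5\theta)m}$ on the second. Start with the most expanded vector of $[a,a+m]$, which grows by at least $M^{(1-4\theta)m}$, and iterate. ∎

Fix $N$. Let $\Omega$ be the set of integer times that lie

- within $K\log M$ of a slow node of scale $1$; or
- within $Km$ of the left end of a bridge of scale $m\le N/4$; or
- within $1000n$ of the time of a cancellation of size $n\ge\log M$.

**Lemma 7.** *If $\ell=t-s\le N$ and $h(s,t)>\beta$, then $|\Omega\cap(s,t]|\ge\ell/K$.*

*Proof.* Call a time $x$ *enclosed at scale $m$* if there are slow nodes $a,b$ of that scale with
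$$a\le x-600m,\qquad b\ge x+600m,\qquad b-a\le Km.$$

*Step 1: a time enclosed at a scale $m\le N/4$ belongs to $\Omega$.* This is clear for $m=1$. It is also clear if $[a,b]$ contains a bridge of scale $m$. Assume that neither holds.

By Lemma 6, consecutive slow nodes in $[a,b]$ are less than $100m$ apart, since otherwise they would form a bridge. So there are slow nodes
$$a'\in[x+300m,\,x+400m],\qquad b'\in[a'+100m,\,a'+200m].$$
Some slow node of scale $m/2$ lies between them. Otherwise Lemma 6, applied at scale $m/2$ to $[a',b']$ and to $[a',a'+2m]$, would make $(a',b')$ a bridge.

Thus $[x+300m,x+600m]$ contains a slow node of scale $m/2$. In the same way, so does $[x-600m,x-300m]$. Hence $x$ is enclosed at scale $m/2$, and induction completes the step.

*Step 2: short intervals.* The interval $[s,t]$ contains a slow node of scale $1$. For $\ell\ge2$ this follows from Lemma 6, and for $\ell=1$ from superadditivity. If $\ell\le K\log M$, the whole interval therefore lies in $\Omega$.

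*Step 3: long intervals.* For $\ell>K\log M$, choose $m$ with $\ell/K<m\le2\ell/K$. The interval contains a slow node of scale $m$, since otherwise $\Delta(s,t)\le5\theta\ell+4m<\beta\ell$. Let $a\le b$ be the first and last such nodes.

If $b-a\ge2400m$, all times in $[a+600m,b-600m]$ are enclosed. Step 1 then gives the conclusion.

If $b-a<2400m$, Lemma 6 gives
$$\Delta(s,a),\ \Delta(a,t)\le(5\theta+10^4/K)\,\ell\le\delta\beta\ell/10.$$
Put $n=\lfloor\beta\ell/4\rfloor$, so that $n\ge\ell/1000\ge\log M$. Both shortfalls are at most $\delta n/2$. Moreover,
$$g(s,a)+g(a,t)-g(s,t)=\Delta(s,t)-\Delta(s,a)-\Delta(a,t)\ge2n.$$
In particular, $a-s\ge n$ and $t-a\ge n$.

Let $\zeta$ and $\zeta'$ be unit vectors most contracted by $T_{a,t}$ and $T_{a,s}$. Since
$$\|T_{s,t}\|\ge\|T_{a,t}\|\,\|T_{a,s}\|\,|\zeta\wedge\zeta'|,$$
we can choose their signs so that $|\zeta-\zeta'|\le2M^{-2n}$. Going back from the endpoints gives
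$$|T_{a,a+n}\zeta|\le M^{-n+\Delta(a,t)},\qquad|T_{a,a-n}\zeta|\le M^{-n+\Delta(s,a)}+2M^{-n}.$$
So $\zeta$ is a cancellation of size $n$ at time $a$, and $[s,t]\subset\Omega$. ∎

### 6.3 Proof of Proposition 2

Let $Z$ be the set of $x\in(0,N]$ such that $h(y,x)>\beta$ for some $0\le y<x$. Lemma 7 and the counting principle give $|Z|\le K|\Omega\cap(0,N]|$.

Take $x\in(0,N]\setminus Z$. Then $g(x-j,x)\ge cj$ for $1\le j\le x$. Let $\zeta_j$ be a unit vector most contracted by $T_j=T_{x,x-j}$. We have
$$\|T_j\|\,|\zeta_j\wedge\zeta_{j+1}|\le|T_j\zeta_{j+1}|\le M/\|T_{j+1}\|.$$
Hence $|\zeta_j\wedge\zeta_{j+1}|\le M^{1-c(2j+1)}$. These angles sum to $O(M^{1-3c})$, and $\zeta_1$ is horizontal. So $\zeta_x$ is horizontal as well.

The vector $\zeta_x$ spans the image of the most expanded direction of $T_{0,x}$. If also $g(x,x+1)\ge1-\theta$, it follows that
$$\|T_{0,x+1}\|\ge\|T_{0,x}\|\,\|A_x\|\,(1-O(M^{-c})).$$
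In that case $D(0,x+1)-D(0,x)\lesssim M^{-c}$. The increment is at most $2$ in all cases, and $D(0,1)=0$ when $g(0,1)\ge1-\theta$. With (4.1), this gives $e_1,e_2\lesssim M^{-\theta}$ and
$$e_N\lesssim M^{-\theta}+\max_x\mathbb P\{x\in\Omega\}.$$

Assume $e_{N/2}\le c_0$. The three parts of $\Omega$ contribute as follows.

- Slow nodes of scale one contribute $O(e_2\log M)$.
- Bridges contribute $O(e_{N/2}^2)$ by Lemma 5, since only $O(K^2)$ pairs matter at each scale.
- Cancellations contribute $O\big(\sum_{n\ge\log M}ne^{-n}\big)$ by Proposition 3.

Therefore
$$e_N\le C_1M^{-\theta}\log M+C_2\,e_{N/2}^2,$$
with constants independent of $N$ and $M$. For large $M$, induction gives $e_N\le2C_1M^{-\theta}\log M$. ∎

### 6.4 Proof of the Theorems

Put $\eta_M=M^{-\theta}\log M$ and $\gamma=\theta/2$.

*Mean exponent.* The mean of $\log|\cos p|$ is $-\log2$, so $(\mathbb Ed_0)\log M=\log(\kappa/2)+O(\eta_M)$. The largest exponent $\lambda_+$ therefore satisfies
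$$\mathbb E\lambda_+=\big(\mathbb Ed_0-\lim_Ne_N\big)\log M=\log(\kappa/2)+O(\eta_M\log M).\tag{6.3}$$
By Pesin's formula [15], this is the metric entropy of $f$.

*One large component.* The average of $\log\|T\|-\log|Te|$ over unit vectors $e$ is at most $\log2$. For each $N$ we can thus fix $e,e'$ for which the expectation of (4.2) on $[0,N]$ is $O(Ne_N+1)$ in both directions of time. For large $N$, some $i$ in the middle third then has $\mathbb P(\Gamma)\ge1-O(\eta_M)$.

We work on the doubled torus $\mathbb R^2/4\pi\mathbb Z^2$, on which $f$ also acts. Let $\mathcal A$ be an $f^k$-invariant set of relative area $w$. Approximate its indicator in $L^1$ by a continuous function $0\le\chi\le1$. Put
$$F=\chi\circ f^{-l},\qquad G=\chi\circ f^l,$$
where $l\in[N/4,N/3]$ is a multiple of $k$. As $N\to\infty$, the oscillations of $F$ on unstable leaves and of $G$ on stable leaves tend to zero. Apply Lemma 2 to a square of side $4\pi-O(M^{-c})$, chosen so that $Q^+$ embeds in the doubled torus. Letting first $N\to\infty$ and then $\chi\to\mathbf 1_{\mathcal A}$, we obtain
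$$w\le w^2+O(\eta_M),$$
uniformly in $k$.

Every $f^k$-invariant set thus has relative area $O(\eta_M)$ or $1-O(\eta_M)$. If all atoms of the invariant $\sigma$-algebra were small, there would be an invariant set of area near $1/2$. So $f^k$ has an ergodic component of area $1-O(\eta_M)$.

Being the unique large component, it is $f$-invariant and hence independent of $k$. The translations by $2\pi\mathbb Z^2$ commute with $f^4$, so they preserve it too. It is therefore the preimage of a set $\Lambda\subset\mathbb T^2$ on which every power of $f$ is ergodic.

Since $0\le\lambda_+\le\log M$, equation (6.3) shows that the exponent on $\Lambda$ is $\log(\kappa/2)+O(\kappa^{-\gamma})$. By Pesin's theorem [15], an ergodic component of positive area with nonzero exponents consists of finitely many cyclically permuted pieces, on which the corresponding power is Bernoulli. All powers are ergodic here, so there is only one piece.

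*Unbounded motion.* The lift of $f^4$ commutes with the translations by $2\pi\mathbb Z^2$. By ergodicity, the points of $\Lambda$ with bounded lifted forward orbit have zero or full measure in $\Lambda$. Suppose the measure is full.

Apply Birkhoff's theorem to the sets of points whose forward orbit stays in a given disc. The time average $\bar p$ of the lifted coordinate $p$ under $f^4$ then exists almost everywhere over $\Lambda$. It is invariant, and it increases by $2\pi$ under translation by $(2\pi,0)$. The condition $\bar p\bmod4\pi\in[0,2\pi)$ therefore selects an $f^4$-invariant half of the large component of the doubled torus. This contradicts ergodicity.

*Absence of drift.* Write the lift as $f(z)=\mathsf Jz+\mathsf b(z)$, where $\mathsf J$ is the rotation by $\pi/2$ and $\mathsf b$ is periodic. The displacement $\mathsf d(z)=f^4(z)-z$ is periodic and satisfies
$$\mathsf d\circ f=\mathsf J\,\mathsf d+\mathsf b\circ f^4-\mathsf b.$$
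Its mean over $\Lambda$ is fixed by $\mathsf J$, and hence vanishes. Birkhoff's theorem gives sublinear growth. This proves Theorem 2.

*The flow.* By Proposition 1, Theorem 2 applies to the map of Sect. 2. The Poincaré map is $f^4$, and its return time in the original units is $(2\pi/B)(1+O(\mu/R))$. The orbits through $\Lambda$ therefore form an ergodic set of relative Liouville measure $1-O(\kappa^{-\gamma})$.

Dividing the exponent of $f^4$ by the mean return time gives (3.1). Abramov's formula gives the same expression for the entropy. Finally, the particle stays within a bounded distance of the guiding centre recorded at its last return, which gives (c). This proves Theorem 1. ∎

## 7. Conclusions

We have shown that the classical analogue of the Hofstadter problem is chaotic on a set of positive Liouville measure, in the sense of all four standard indicators used in [2]. In the regime (2.2), one chaotic component occupies nearly the whole shell, and its exponent is given by (3.1). The argument is stable under $C^5$-small area-preserving perturbations of the kick map.

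The result has three limitations.

- The threshold $\kappa_0$ comes from a compactness argument and is not explicit. We make no claim at the moderate parameters simulated in [2].
- We have excluded the windows where $\cos2R$ is small, in which the mismatch used in Test II disappears.
- We have proved two features of a random walk, unboundedness and absence of drift, but not the diffusive law that the random walk indicator of [2] is designed to detect. That would call for quantitative control of how long chaotic orbits linger near regular islands.
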